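\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thrm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tK}{\widetilde{\mathcal{K}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\intg}{\mathrm{int}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
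\DeclareMathOperator{\ad}{ad}

\title{Borel's extension theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Over a complete non-archimedean field of characteristic $p$, we determine which analytic maps from the punctured disc to the Siegel moduli space extend to its minimal compactification. In particular, every map whose image meets the ordinary locus extends. An arbitrary family of abelian varieties with level structure need not extend, but we show that it always does so after a $p$-power isogeny. The main step is a removable singularities theorem for overconvergent $(\varphi,\nabla)$-modules. Finally, we deduce a version of Borel's algebraicity theorem, for sources of any dimension.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Let $\cA_{g,N}$ be the moduli space of principally polarised abelian varieties of dimension $g$ with full level $N\geq3$ structure. Borel \cite{borel} proved that a holomorphic map from the punctured disc to $\cA_{g,N}(\mathbb{C})$ extends to a map from the disc to the minimal compactification $\cA_{g,N}^{\min}$. He deduced that holomorphic maps from algebraic varieties to $\cA_{g,N}(\mathbb{C})$ are algebraic.

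The same questions make sense over non-archimedean fields, and in characteristic zero much is known. Javanpeykar and Vezzani \cite{jv} showed that $\cA_{g,N}$ contains no entire curves when the residue characteristic is zero, and Sun \cite{sun} proved algebraicity for moduli of curves. Oswal, Shankar and Zhu \cite{osz} proved both of Borel's theorems over discretely valued $p$-adic fields; see \cite{op,bosy} for local and exceptional Shimura varieties. This paper treats the remaining fields, those of characteristic $p$. Here Cherry \cite{cherry} has proved a big Picard theorem for maps to curves, and there are results on the algebraic hyperbolicity of $\cA_{g,N}$ \cite{alex,hk}, but we know of no earlier extension theorem for $g\geq2$.

The literal analogue of Borel's theorem is false. There are non-constant families of supersingular abelian surfaces over $\mathbb{P}^1$ \cite{mb}, and pulling one back along a function with an essential singularity gives a family that does not extend. These families are isogenous to constant ones, and our main results say that this is the only thing that can go wrong. Let $K$ be a complete, algebraically closed non-archimedean field of characteristic $p\nmid N$, let $D$ be a closed disc over $K$ and let $D^\times=D\setminus\{0\}$.

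\begin{thrm}[\ref{main}] An analytic map $f:D^\times\to\cA_{g,N,K}^\an$ extends to $D\to\cA_{g,N,K}^{\min,\an}$ if and only if its geometric generic $p$-divisible group can be defined over the algebraic closure of the field of meromorphic germs at $0$. In particular, $f$ extends if one of its fibres has $p$-rank at least $g-1$.
\end{thrm}

\begin{thrm}[\ref{isog}] Every analytic family of principally polarised abelian varieties with level $N$ structure on $D^\times$ admits a $p$-power isogeny to the restriction of a semi-abelian scheme on $D$. Every such family on a smooth affine algebraic curve admits a $p$-power isogeny to an algebraic abelian scheme.
\end{thrm}

There is no restriction on $p$ or on the reduction of the fibres, and the bound $g-1$ is optimal. Whether $f$ extends is unaffected by enlarging the ground field, so the first theorem also applies over fields such as $\mathbb{F}_q(\!(\varpi)\!)$. It implies that an analytic map from an integral variety of any dimension to $\cA_{g,N,K}$ is algebraic as soon as it meets the ordinary locus, or lands in one of Oort's central leaves (Corollary \ref{alg}). We do not prove an extension theorem for polydiscs.

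The strategy is to extend the $F$-isocrystal of the family first. In \S\ref{s1} we introduce rings of overconvergent series lifting the functions on annuli. They are variants of rings studied by Kedlaya \cite{ked} and by Lazda and P\'al \cite{lp}, whose arguments give their basic properties. Over these rings we construct sections which are infinitely divisible by the left inverse $\psi$ of Frobenius. That $\psi$ improves overconvergence goes back to Dwork and is used in a similar way by Cherbonnier and Colmez \cite{cc}; the special role of the largest slope is familiar from de Jong \cite{dj}.

In \S\ref{s2} we show that, for a module with semistable reduction along circles tending to the puncture, these sections generate a submodule which extends over the puncture. A Liouville-type argument then handles extensions of such modules. In \S\ref{s3} we apply this to abelian varieties, and convert the extension of the isocrystal into a growth estimate for the Hodge bundle.

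\section{Overconvergent $(\varphi,\nabla)$-modules on a punctured disc}\label{s1}

Throughout, $K$ is an algebraically closed field of characteristic $p$, complete for a non-trivial real valuation $v$. The letter $C$ denotes a positive integer constant, which may change from line to line. The letter $I$ denotes a compact subinterval of $(0,\infty)$, and as a subscript $t$ means $\{t\}$. We let $\cO_I$ be the ring of Laurent series $\sum c_jz^j$ over $K$ with $v(c_j)+jt\to\infty$ for all $t\in I$. It carries the Gauss valuations $v_t=\min_j\{v(c_j)+jt\}$, and $\cO_t^\circ\subset\cO_t$ is defined by $v_t\geq0$.

To lift these rings, consider series $f=\sum_{j\in\Z}f_jz^j$ with $f_j\in W(K)[1/p]$ and $v_p(f):=\inf_jv_p(f_j)>-\infty$. Write $f_j=\sum_ip^i[f_{ij}]$, call the $f_{ij}$ the \emph{digits} of $f$, and for $r>0$ and $l\in\Z$ put
$$\nu_{r,t}(f)=\inf_{i,j}\{i+r(v(f_{ij})+jt)\},\qquad w_{l,t}(f)=\inf_{i\leq l,\;j}\{v(f_{ij})+jt\}.$$
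For vectors and matrices we take the minimum over all entries. Let $R_I^r$ be the set of series such that $i+r(v(f_{ij})+jt)\to\infty$ as $i+|j|\to\infty$, for all $t\in I$, and let $R_I=\bigcup_{r>0}R_I^r$. We will use the following subrings:
\begin{itemize}
\item the constant series $\cK^r\subset R_I^r$ and $\cK\subset R_I$, for which we drop $t$ from the notation;
\item the power series $R_a^+\subset R_a$, which lie in $R_I$ whenever $I\subset[a,\infty)$;
\item the ring $R_t^\circ\subset R_t$ of series with $w_{l,t}\geq0$ for all $l$.
\end{itemize}
A superscript `int' denotes the subring where $v_p\geq0$. Thus $R_I^\intg/p=\cO_I$, and $R_t^{\circ,\intg}$ is a $p$-adically complete lift of $\cO_t^\circ$.

By the usual estimates for Witt vectors \cite[\S5.1]{kl}, $R_I^r$ is a ring, the $\nu_{r,t}$ with $t\in I$ are valuations on it, and $R_I^{r,\intg}$ is complete for them. Moreover $w_{l,t}(fg)\geq\min_{i+i'\leq l}\{w_{i,t}(f)+w_{i',t}(g)\}$. The definition gives the interpolation inequality
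\begin{equation}\label{interp}
\nu_{s,t}(f)\geq(1-s/r)v_p(f)+(s/r)\nu_{r,t}(f)\qquad(0<s\leq r).
\end{equation}
Let $\sigma$ be the Witt vector Frobenius, and define operators on series by
$$\sigma(f)=\sum\sigma(f_j)z^{pj},\qquad\psi(f)=\sum\sigma^{-1}(f_{pj})z^j,\qquad\theta(f)=\sum jf_jz^j.$$
They preserve $R_I$, $R_a^+$ and $R_t^\circ$, and they satisfy
\begin{equation}\label{frob}
\nu_{r,t}(\sigma f)=\nu_{pr,t}(f),\qquad\nu_{pr,t}(\psi f)\geq\nu_{r,t}(f),\qquad w_{l,t}(\psi f)\geq w_{l,t}(f)/p.
\end{equation}
If $f\in R_t^\circ$ then $\nu_{r,t}(f)\geq v_p(f)$ for every $r$. Conversely, for $f\in R_t$, dividing by $p^kr$ shows that
\begin{equation}\label{crit}
\nu_{p^kr,t}(f)\geq-C(k+1)\text{ for infinitely many }k\quad\Longrightarrow\quad f\in R_t^\circ.
\end{equation}
The proof of the first lemma follows those of the analogous statements in \cite[\S\S1--2]{lp}.

\begin{lem}\label{rings} Let $R$ be $R_I$ or $R_a^+$.
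\begin{enumerate}
\item The pair $(R^\intg,p)$ is Henselian. So is $(S_a,p)$, where $S_a=\bigcap_{b>a}R_{[a,b]}^\intg$.
\item The ring $R$ is a PID, and its non-zero $\theta$-stable ideals are generated by powers of $z$.
\end{enumerate}
\end{lem}

\begin{proof} Write $\nu_r$ for $\min_{t\in I}\nu_{r,t}$, respectively $\nu_{r,a}$. For $h\in R^\intg$, (\ref{interp}) gives $\nu_r(ph)\geq1/2$ for small $r$. Hence $1+ph$ is a unit, and the same argument shows that $\cK$ is a field. Likewise, for a monic polynomial congruent to $x^n(x-1)$ modulo $p$, Newton's method started at $1$ converges to a root in $1+pR^\intg$. These two properties characterise Henselian pairs \cite[Tag 09XI]{stacks}. They pass to $S_a$ because the inverse and the root are unique.

Now let $f\in R^\intg$ be non-zero modulo $p$. By Weierstrass preparation over $K$, after multiplying by a unit we have $f=P+ph$, where $P=\prod_{i=1}^n(z-[\alpha_i])$ and the $\alpha_i$ lie in the annulus or disc in question. Expanding $(z^j-[\alpha_i]^j)/(z-[\alpha_i])$ shows that we can divide by $P$ in $R^\intg$, with remainder a polynomial of degree $<n$. In doing so $\nu_r$ drops by at most $Cr$. For small $r$ we have $\nu_r(ph)>Cr$, so by successive approximation we can also divide by $f$. Write $h=qf+\rho$ with $\rho\in\cK[z]$. Then $(1-pq)f=P+p\rho$, so $f$ is a unit times a polynomial. Thus every ideal of $R$ is generated by its intersection with $\cK[z]$, and both claims follow from the corresponding facts for $\cK[z]$.
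\end{proof}

\begin{defn} A \emph{$(\varphi,\nabla)$-module} $M$ on $[a,\infty)$ is a family of finite free $R_I$-modules $M_I$, for $I\subset[a,\infty)$, compatible with restriction, together with compatible operators $\varphi$ and $\theta$. We require that $\varphi$ is $\sigma$-linear and takes bases to bases, that $\theta$ is additive with $\theta(fm)=\theta(f)m+f\theta(m)$, and that $\theta\varphi=p\varphi\theta$. A \emph{global section} is a compatible family of elements of the $M_I$.
\end{defn}

Given a basis, we write $\Phi$, $\Phi_k$ and $\Theta$ for the matrices of $\varphi$, $\varphi^k$ and $\theta$. There are the usual tensor products and duals. In a finitely generated module with connection the annihilator of the torsion is $\theta$-stable, so by Lemma \ref{rings} every $\theta$-stable submodule of $M_I$ is a direct summand. If it is also $\varphi$-stable, then taking determinants shows that $\varphi$ takes bases to bases on both the submodule and the quotient.

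We define $\psi$ on $M$ by $\psi(f\varphi(m))=\psi(f)m$. In co-ordinates, $\psi^k$ is $y\mapsto\psi^k(\Phi_k^{-1}y)$, and for $m\in M_I$ we have
\begin{equation}\label{decomp}
m=\sum_{i=0}^{p^k-1}z^{-i}\varphi^k\psi^k(z^im).
\end{equation}

A $p$-torsion-free ring $S$ with a lift of Frobenius has a functorial, Frobenius-compatible map $S\to W(S/p)$. Let $\Omega_t$ be an algebraic closure of $\Frac\cO_t$, with an extension of $v_t$, and define $w_l$ on $W(\Omega_t)[1/p]$ using digits as above. We obtain an embedding $R_t\to W(\Omega_t)[1/p]$ which sends $z$ to $[z]$ and preserves $v_p$. It sends $R_t^{\circ,\intg}$ into $W(\cO_t^\circ)$, so $w_l(f)\geq w_{l,t}(f)$. The \emph{slopes} of $M$ are those of the isocrystal $M_t\otimes W(\Omega_t)[1/p]$. By functoriality they do not depend on $t$.

We now come to the two tools on which the paper rests. For a vector or matrix $y$ over $R_t^\intg$, let $\gamma_t(y)$ be the least $\gamma\geq0$ such that $w_{l,t}(y)\geq-\gamma(l+1)$ for all $l\geq0$. It is finite because $\nu_{r,t}(y)>-\infty$ for some $r$.

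\begin{lem}\label{contract} Let $d,h\geq1$ be integers, and let $G$ be a square matrix over $R_t$ with $v_p(G)\geq-h$ and $\gamma_t(p^hG)\leq h$. Put $\Psi(y)=\psi^d(Gy)$. If the vectors $y,\Psi y,\ldots,\Psi^ny$ all have entries in $R_t^\intg$, then
$$\gamma_t(\Psi^ny)\leq2h(3/4)^n\gamma_t(y)+4h^2.$$
\end{lem}

\begin{proof} Let $\alpha(y)$ be the least $\alpha\geq0$ with $w_{l,t}(y)\geq-\alpha(l+2h)$ for all $l\geq0$, so that $\alpha\leq\gamma_t\leq2h\alpha$. For $l\geq0$ we have
$$w_{l,t}(Gy)=w_{l+h,t}(p^hGy)\geq-h(l+h+1)-\alpha(y)(l+3h)\geq-\left(h+\tfrac32\alpha(y)\right)(l+2h).$$
By (\ref{frob}), $\alpha(\Psi y)\leq\frac{h}{2}+\frac34\alpha(y)$. Iterating gives $\alpha(\Psi^ny)\leq(3/4)^n\alpha(y)+2h$.
\end{proof}

We call a subset of $M_I$ \emph{uniform} if there is a $C$ such that the co-ordinate vectors $y$ of its elements satisfy $v_p(y)\geq-C$ and $\gamma_t(p^Cy)\leq C$ at both endpoints $t$ of $I$. Equivalently, $v_p$ is bounded below on it, and so are the $\nu_{r,t}$ with $t\in I$, for some fixed $r$. This does not depend on the basis.

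\begin{prop}\label{div} Let $X$ be a non-zero $(\varphi,\nabla)$-module with largest slope $c/d$, where $d\geq1$, and put $\Psi=p^c\psi^d$. After extending $K$ and increasing $a$, there are global sections $\ell_0,\ell_1,\ldots$ of $X$, forming a uniform subset of each $X_I$, such that $\ell_0\neq0$ and $\Psi\ell_{k+1}=\ell_k$ for all $k$.
\end{prop}

\begin{proof} We construct long finite chains on larger and larger annuli, and then take a limit. Fix $t_0>a$ and a basis of $X_{[a,m]}$ for each integer $m>t_0$.

By the Dieudonn\'e--Manin theorem, $X_{t_0}\otimes W(\Omega_{t_0})[1/p]$ is the direct sum of a part with a basis fixed by $p^c\varphi^{-d}$ and a part on which $p^c\varphi^{-d}$ is topologically nilpotent. Let $\lambda(x)$ be the co-ordinate vector of the first component of $x$, so that $\lambda\varphi^d=p^c\sigma^d\lambda$. For each integer $n>t_0$ choose $x_n\in X_{[a,n]}$ with $v_p(\lambda x_n)=0$.

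In the basis of $X_{[a,m]}$, with $m\leq n$, the vector $p^{ck}\Phi_{dk}^{-1}x_n$ is obtained by applying $\sigma^{dk}$ to the co-ordinates of $(p^c\varphi^{-d})^kx_n$. So there are constants $C_m$, independent of $n$, and integers $k_0(n)$, such that this vector has $v_p\geq-C_m$ for all $m\leq n$ and $k\geq k_0(n)$. The same bound then holds for
$$\Psi^k(z^ix_n)=\psi^{dk}(z^ip^{ck}\Phi_{dk}^{-1}x_n),\qquad i\geq0.$$
Neither $\psi$ nor multiplication by $z$ increases $\gamma_t$. Hence Lemma \ref{contract}, applied from step $k_0(n)$ onwards, gives uniform sets $B_m\subset X_{[a,m]}$ and integers $k_1(n)$ such that
$$\Psi^k(z^ix_n)\in B_m\qquad\text{for all }m\leq n,\ i\geq0,\ k\geq k_1(n).$$

Next we make sure that the limit will not vanish. By (\ref{decomp}),
$$\lambda x_n=\sum_{0\leq i<p^{dk}}[z]^{-i}\sigma^{dk}\lambda\Psi^k(z^ix_n),$$
so for some $i$ we have $w_0(\lambda\Psi^k(z^ix_n))\leq t_0+p^{-dk}w_0(\lambda x_n)$. Since $w_0(\lambda x_n)$ is finite, we may choose $k(n)\geq k_1(n)+n$ and $i(n)\geq 0$ such that the elements
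$$\ell_k^{(n)}=\Psi^{k(n)-k}(z^{i(n)}x_n),\qquad0\leq k\leq n,$$
satisfy $w_0(\lambda\ell_0^{(n)})\leq t_0+1$. Fix one $m$. For $y\in B_m$ we have $w_0(\lambda y)\geq w_{C,t_0}(y)-C$, so $w_{C,t_0}(\ell_0^{(n)})$ is bounded above independently of $n$.

Finally, fix a non-principal ultrafilter on the positive integers. Let $K'$ be the quotient of the perfect ring $\ell^\infty(K)$ of bounded sequences by the sequences tending to $0$ along it. This is a complete, algebraically closed extension of $K$. In a uniform sequence in $R_{[a,m]}$ each digit is bounded, so the homomorphism $W(\ell^\infty(K))\to W(K')$ defines a limit series over $K'$. It satisfies the same bounds, and therefore converges on every $I\subset(a,m)$. On such an $I$ the terms with $|j|$ large are small uniformly in $n$. Hence taking limits is $R_{[a,m]}$-linear, and it clearly commutes with $\psi$.

The limits $\ell_k$ of the $\ell_k^{(n)}$ are therefore independent of the chosen bases. After increasing $a$ they are global sections, they form a uniform set, and $\Psi\ell_{k+1}=\ell_k$. As $t_0\in(a,m)$, the infimum defining $w_{C,t_0}(\ell_0^{(n)})$ is attained within a finite set of digits independent of $n$. So $\ell_0\neq0$.
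\end{proof}

\section{A removable singularities theorem}\label{s2}

We now single out two classes of $(\varphi,\nabla)$-modules. The first expresses semistable reduction along circles tending to the puncture, and the second expresses semistable reduction at the puncture itself.

\begin{defn} Let $M$ be a $(\varphi,\nabla)$-module on $[a,\infty)$.
\begin{itemize}
\item A basis of $M_t$ is \emph{good} if $\Phi$, $\Phi^{-1}$ and $\Theta$ have entries in $R_t^\circ$. We say that $M$ is \emph{admissible} if $M_t$ has a good basis for an unbounded set of $t$.
\item We say that $M$ is \emph{regular} if it has a basis of global sections in which $\Phi$, $\Phi^{-1}$ and $\Theta$ have entries in $R_a^+$ and the residue $\Theta(0)$ is nilpotent. The $R_a^+$-span $M^+$ of such a basis is a \emph{regular model}.
\end{itemize}
\end{defn}

An \emph{enlargement} is a finite succession of the following operations: replacing $K$ by a complete, algebraically closed extension, replacing $z$ by $z^{1/m}$ with $p\nmid m$, and increasing $a$. Both classes are preserved by enlargements, tensor products, exterior powers and duals. The aim of this section is the following.

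\begin{theo}\label{removable} Every admissible $(\varphi,\nabla)$-module becomes regular after an enlargement.
\end{theo}

We will first produce one regular submodule, and then show that regularity is stable under extensions. To control determinants we begin in rank one.

\begin{lem}\label{rankone} If $\Lambda$ has rank one then, after increasing $a$, the module $\Lambda^{\otimes p(p-1)}$ has a global generator $u$ with $\varphi u=p^\mu u$ for some $\mu\in\Z$.
\end{lem}

\begin{proof} Take a generator $u_0$ of $\Lambda_I$. After rescaling $\varphi$ by a power of $p$ we have $\varphi u_0=\phi_0u_0$ with $\phi_0$ a unit of $R_I^\intg$. Then $u_1=(\phi_0^{-1}u_0^{\otimes(p-1)})^{\otimes p}$ satisfies $\varphi u_1=\phi u_1$, where $\phi=(\phi_0^p/\sigma\phi_0)^p\equiv1$ modulo $p^2$. By (\ref{interp}), $\log$ and $\exp$ converge on $1+p^2R_I^\intg$ and $p^2R_I^\intg$ respectively. Put $y=\log\phi$ and $\theta u_1=\eta u_1$. The relation $\theta\varphi=p\varphi\theta$ reads $\theta y=p\sigma(\eta)-\eta$.

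For $j\neq0$ let $x_j=\eta_j/j$. Then $y_j=\sigma(x_{j/p})-x_j$, where the first term is absent if $p\nmid j$. By induction on $v_p(j)$ we get $x_j\in p^2W(K)$. Choose $x_0\in p^2W(K)$ with $\sigma x_0-x_0=y_0$. Then $w_l(x_0)\geq\min\{0,w_l(y_0)/p\}$, so $x_0\in\cK$. Since $\nu_r(x_j)=\nu_r(\eta_j)-v_p(j)$, the series $x=\sum x_jz^j$ lies in $p^2R_{I'}^\intg$ for every $I'$ in the interior of $I$. On $I'$ the generator $\exp(-x)u_1$ is fixed by $\varphi$. The $\sigma$-invariants of $R_{I'}$ are $\Q_p$, so these generators glue after rescaling.
\end{proof}

\begin{prop}\label{sub} Let $X$ be a non-zero $(\varphi,\nabla)$-submodule of an admissible module $M$. After an enlargement, $X$ contains a non-zero regular submodule.
\end{prop}

\begin{proof} Take $\ell_k$ as in Proposition \ref{div}, and fix good bases of $M_t$ for $t$ in an unbounded set $T\subset[a,\infty)$. Let $\Gamma$ be the set of global sections of $X$ whose co-ordinates in each of these bases lie in $R_t^\circ$. It is stable under $\varphi$ and $\theta$. Since $\ell_0=\Psi^k\ell_k$ and the $\ell_k$ are uniform, (\ref{frob}) gives, in a good basis and for small $r$,
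$$\nu_{p^{dk}r,t}(\ell_0)\geq\nu_{r,t}(\ell_k)-Ck\geq-C(k+1).$$
So $\ell_0\in\Gamma$ by (\ref{crit}). The modules $Y_I=R_I\Gamma$ therefore form a submodule $Y\subset X$ of some rank $n>0$.

Put $m=p(p-1)$, and let $u$ be a generator of $(\det Y)^{\otimes m}$ as in Lemma \ref{rankone}. We view it in $M'=(\wedge^nM)^{\otimes m}$, which has the induced good bases.

\begin{claim} If a global section $gu$ has co-ordinates in $R_t^\circ$ for all $t\in T$, then $g\in R_a^+$.
\end{claim}

\begin{proof}[Proof of Claim] As $R_tu$ is a direct summand, there is a linear form $\pi$ on $M'_t$ with $\pi(u)=1$. Then $\sigma^k(g)=p^{-\mu k}\pi(\varphi^k(gu))$. The co-ordinates of $\varphi^k(gu)$ lie in $R_t^\circ$ and have $v_p\geq-C(k+1)$. For $r$ small enough that $\pi$ is defined over $R_t^r$, we get $\nu_{p^kr,t}(g)=\nu_{r,t}(\sigma^kg)\geq-C(k+1)$. Hence $g\in R_t^\circ$ by (\ref{crit}). As $T$ is unbounded, $g$ has no terms of negative degree.
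\end{proof}

Choose independent $y_1,\ldots,y_n\in\Gamma$ and put $\delta=y_1\wedge\cdots\wedge y_n$. For $y\in\Gamma$ let $\delta_i$ be obtained by replacing $y_i$ with $y$. By the claim, $\delta^{\otimes m}=gu$ and $\delta_i\otimes\delta^{\otimes(m-1)}=g_iu$ with $g,g_i\in R_a^+$, and Cramer's rule gives $gy=\sum g_iy_i$. Since $R_a^+$ is a PID, $Y^+=R_a^+\Gamma$ is free of rank $n$, and $Y^+\otimes R_I=Y_I$. In a basis of $Y^+$ the matrices $\Phi$ and $\Theta$ have entries in $R_a^+$, and
\begin{equation}\label{horiz}
\theta\Phi+\Theta\Phi=p\Phi\sigma(\Theta).
\end{equation}

It remains to adjust $Y^+$ at $z=0$. By (\ref{horiz}) the ideal $(\det\Phi)$ is $\theta$-stable, so it is generated by a power of $z$. Thus $\Phi$ is an isomorphism of regular singular connections over $R_a^+[1/z]$. It follows that $\alpha\mapsto p\sigma(\alpha)$ permutes the eigenvalues of $\Theta(0)$ modulo $\Z$, where $\sigma$ is extended isometrically to an algebraic closure of $W(K)[1/p]$. If $\alpha=p^k\sigma^k(\alpha)+j$ with $k\geq1$ and $j\in\Z$, then $\alpha=j/(1-p^k)$. So after replacing $z$ by a root of order prime to $p$, the eigenvalues are integers.

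Shearing transformations now give a $\theta$-stable lattice in $Y^+[1/z]$ with nilpotent residue. In a basis of this lattice, comparing lowest order terms in (\ref{horiz}) shows that $\Phi$ has no pole at $0$, and similarly for $\Phi^{-1}$. So $Y$ is regular.
\end{proof}

To treat extensions we need to integrate polar parts, and this introduces unbounded powers of $p$. Let $\tK^r$ be the Fr\'echet completion of $\cK^r$ for the valuations $\nu_s$ with $0<s\leq r$. This is the extended Robba ring of \cite[\S\S5.1--5.2]{kl}. The map $\sigma$ identifies $\tK^r$ with $\tK^{r/p}$, and for $x\neq0$ the function $s\mapsto\nu_s(x)$ is finite and concave. Moreover, for $x\in\tK^r$,
\begin{equation}\label{bdd}
\nu_s(x)\geq-C\text{ for arbitrarily small }s\quad\Longrightarrow\quad x\in\cK^r\text{ and }v_p(x)\geq-C.
\end{equation}
Indeed, approximate $x$ by elements of $\cK^r$ and discard their digits of index $<-C$. If an approximation has $\nu_s\geq-C$, its discarded part has $\nu_{s'}\geq-C-1+s'/s$ for $s'\geq s$. So the discarded parts tend to $0$, and the rest converges in $p^{-C}\cK^{r,\intg}$.

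For $b>a$ let $\cR_b$ be the ring of series $\sum f_jz^j$ with coefficients in some $\tK^r$ such that $\nu_s(f_j)+sjt\to\infty$ as $|j|\to\infty$, for all $0<s\leq r$ and $a\leq t<b$. Let $\cR^+$ be the subring of power series, and let $P_b=\cR_b/\cR^+$. We identify $P_b$ with the series having only terms of negative degree. The operators $\sigma,\psi,\theta$ act on it, and it carries the functions $\nu_{s,t}=\min_j\{\nu_s(f_j)+sjt\}$.

Call an element of $P_b$ \emph{bounded} if its coefficients lie in $\cK$ with $v_p$ bounded below. By (\ref{bdd}) it then lies in $R_I$ for all $I\subset[a,b)$. The bounded elements form an $R_a^+$-submodule stable under $\sigma,\psi$ and $\theta$.

\begin{lem}\label{dwork} Let $V^+$ be a regular model. After increasing $a$, the operator $\theta$ is bijective on $V^+\otimes P_b$ for all $b>a$.
\end{lem}

\begin{proof} This is a form of Dwork's trick. Choose $r$ such that $\Phi^{\pm1}$ and $\Theta=\sum\Theta_jz^j$ are defined over $R_a^r$. There is a unique formal matrix $U=1+\sum_{j\geq1}U_jz^j$ with $\theta U+\Theta U=U\Theta_0$, given by
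$$(j+\ad\Theta_0)U_j=-\sum_{l\geq1}\Theta_lU_{j-l}.$$
Since $\ad\Theta_0$ is nilpotent and $v_p(j!)\leq j$, the $U_j$ are defined over $\cK^r$ and satisfy $\nu_s(U_j)\geq-Cj$ for $0<s\leq r$. The coefficients of $U^{-1}$ then satisfy the same bound. After increasing $a$, the series $U^{\pm1}$ therefore converge for $s\in[r/p,r]$ and $t\geq a$.

The matrix $U^{-1}\Phi\sigma(U)$ satisfies (\ref{horiz}) with $\Theta_0$ in place of $\Theta$, so it is constant. The resulting identity $U=\Phi\sigma(U)\Phi(0)^{-1}$ propagates the convergence of $U^{\pm1}$ from $s$ to $s/p$. Thus $U$ is invertible over $\cR^+$, and we may assume that $\Theta=\Theta_0$. Now $\theta$ acts on the coefficient of $z^j$ by $j+\Theta_0$. Inverting this for $j<0$ lowers $\nu_s$ by $O(1+\log|j|)$, which is harmless because the condition $t<b$ is open.
\end{proof}

The next proposition is the place where we use that our annuli reach all the way to the puncture.

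\begin{prop}\label{liouville} Let $V^+$ be a regular model, and let $x_b\in V^+\otimes P_b$ be given for all $b>a$. Suppose that $\theta x_b$, $\varphi x_b-x_b$ and $x_{b'}-x_b$ are bounded for all $b'>b>a$. Then every $x_b$ is bounded.
\end{prop}

\begin{proof} We use induction on the rank. We are free to increase $a$ and, by (\ref{bdd}), to extend $K$.

Suppose first that all slopes of $V$ are $\geq0$. Then $v_p(\Phi_k)$ is bounded below, so $\varphi$ stabilises a lattice over the valuation ring of $v_p$ in $\Frac R_a^+$. In other words, there is an invertible matrix $Q$ over $\Frac R_a^+$ such that $G=Q^{-1}\Phi\sigma(Q)$ has $v_p(G)\geq0$. For all but finitely many $t$ the matrix $Q$ is invertible over $R_t$; fix such a $t\in[a,b)$. By (\ref{interp}) there is an $r$ with $\nu_{s,t}(G)\geq-Cs$ and $\nu_{s,t}(Q^{\pm1})\geq-C$ for all $s\leq r$. From
$$\Phi_k=Q\,G\,\sigma(G)\cdots\sigma^{k-1}(G)\,\sigma^k(Q)^{-1}$$
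we get $\nu_{s,t}(\Phi_k)\geq-C$ for all $k$ and all $s\leq r/p^k$. Now
$$x_b=\varphi^kx_b-\sum_{l<k}\varphi^l(\varphi x_b-x_b),$$
and $\varphi x_b-x_b$ is bounded. After decreasing $r$, it follows that $\nu_{r/p^k,t}(x_b)\geq-C$ for all $k$. So $x_b$ is bounded by (\ref{bdd}).

Suppose now that $V$ has a negative slope. Then the largest slope $c/d$ of $V^\vee$ is positive. Take $\ell_k$ in $V^\vee$ as in Proposition \ref{div}, scaled so that $v_p(\ell_k)\geq0$ in a basis of $(V^+)^\vee$. In this basis Lemma \ref{contract} applies with a single $h$ for all $t\geq a$, because $\Phi_d^{-1}$ has entries in $R_a^+$. Applying it to $\ell_k=\Psi^n\ell_{k+n}$ and letting $n\to\infty$ gives $\gamma_t(\ell_k)\leq4h^2$ for all $t$. Hence $\ell_k$ has no terms of negative degree, that is $\ell_k\in(V^+)^\vee$.

\begin{claim} The element $\ell_0(x_b)\in P_b$ is bounded for all $b$.
\end{claim}

\begin{proof}[Proof of Claim] Write $\Psi=p^c\psi^d$ on $P_b$ as well, so that $(\Psi\ell)(x)=\Psi(\ell(\varphi^dx))$. The element $y=\varphi^dx_b-x_b$ is bounded, and
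$$\ell_k(x_b)=\Psi(\ell_{k+1}(x_b))+\Psi(\ell_{k+1}(y)).$$
Fix $r$ small and $t\in[a,b)$. By uniformity, $\Psi^l(\ell_{k+l}(y))$ has $v_p\geq cl-C$ and $\nu_{s,t}\geq cl-C$ for $s\leq r$, with $C$ independent of $k$ and $l$. Since $c>0$, the sum $\beta_k=\sum_{l\geq1}\Psi^l(\ell_{k+l}(y))$ converges to a bounded element. The differences $\zeta_k=\ell_k(x_b)-\beta_k$ satisfy
$$\zeta_k=\Psi\zeta_{k+1},\qquad\nu_{r,t}(\zeta_k)\geq-C.$$
If we add a bounded element $x'$ to $x_b$ then the sum telescopes, and $\zeta_0$ changes by $\lim_l\Psi^l(\ell_l(x'))=0$. So $\zeta_0$ does not depend on $b$.

Let $\zeta$ be the coefficient of $z^{-j}$ in $\zeta_0$, where $j\geq1$. It is obtained by applying $p^{ck}\sigma^{-dk}$ to the coefficient of $z^{-jp^{dk}}$ in $\zeta_k$. So for $s=p^{dk}r$ we have $\zeta\in\tK^s$ and $\nu_s(\zeta)\geq st-C$. Thus $\limsup_{s\to\infty}\nu_s(\zeta)/s\geq t$. As $b$ is arbitrary this holds for every $t$, which is impossible for a finite concave function. Hence $\zeta_0=0$ and $\ell_0(x_b)=\beta_0$.
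\end{proof}

Let $J$ be the set of $\ell\in(V^+)^\vee$ such that $\ell(x_b)$ is bounded for all $b$. It is a non-zero submodule, and the hypotheses make it stable under $\theta$ and $\varphi$. Its saturation $J'$ is a regular model, and by Lemma \ref{rings} some power $z^n$ kills $J'/J$. The image of $x_b$ in $J'^\vee\otimes P_b$ is therefore the sum of a bounded element and a finite sum $\sum_{j=1}^n\xi_jz^{-j}$. Since $\theta x_b$ is bounded and $\Theta(0)-j$ is invertible over $\cK$, descending induction on $j$ shows that each $\xi_j$ has entries in $\cK$.

So this image is bounded. After subtracting bounded elements, we may assume that every $x_b$ lies in $V_1^+\otimes P_b$, where $V_1^+=\ker(V^+\to J'^\vee)$. This is a regular model of smaller rank, and we conclude by induction.
\end{proof}

\begin{cor}\label{ext} Let $0\to M'\to M\to M''\to0$ be an exact sequence of $(\varphi,\nabla)$-modules with $M'$ and $M''$ regular. Then $M$ is regular after increasing $a$.
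\end{cor}

\begin{proof} Let $V=\Hom(M'',M')$, with its induced regular model $V^+$, and increase $a$ as in Lemma \ref{dwork}. Choose a linear splitting $s_b$ over each $[a,b]$. The elements $\theta s_b$, $\varphi s_b-s_b$ and $s_{b'}-s_b$ lie in $V_{[a,b]}$. Let $x_b\in V^+\otimes P_b$ be the unique element such that $\theta x_b$ is the polar part of $\theta s_b$. Since $\theta$ is injective on $V^+\otimes P_b$, the elements $\varphi x_b-x_b$ and $x_{b'}-x_b$ are the polar parts of $\varphi s_b-s_b$ and $s_{b'}-s_b$.

By Proposition \ref{liouville} each $x_b$ is bounded, so $s_b-x_b$ is a splitting over $[a,b)$. For varying $b$ these splittings differ by elements of $V^+$, so any one of them extends to a global splitting $s$. By construction $\theta s$ and $\varphi s-s$ lie in $V^+$. Thus $M'^+\oplus s(M''^+)$ is a regular model of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{removable}] Let $M$ be admissible, and let $M'\subsetneq M$ be a regular submodule of rank $n\geq0$. Then $\det M'\otimes(M/M')$ is a non-zero submodule of the admissible module $\wedge^{n+1}M$. By Proposition \ref{sub}, after an enlargement it contains a non-zero regular submodule. Twisting by $(\det M')^\vee$, so does $M/M'$. By Corollary \ref{ext} the inverse image of this submodule in $M$ is regular. It is strictly larger than $M'$, so after finitely many steps we reach $M$.
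\end{proof}

\section{Extension and algebraicity for families of abelian varieties}\label{s3}

Fix $N\geq3$ prime to $p$, and write $\cA$ for $\cA_{g,N}$ viewed as a scheme over $\Z_p$. After rescaling $z$ we may assume that $D=\{v(z)\geq a\}$ with $a>0$. In this section we keep $a$ in $v(K^\times)$.

Let $\cX$ be $D$, $D^\times$ or the analytification of a smooth connected affine curve. Coherent sheaves on $\cX$ have no higher cohomology, by Kiehl's Theorem B. It follows that non-zero finitely generated ideals of $\cO(\cX)$ are invertible, that is $\cO(\cX)$ is a Pr\"ufer domain, and in particular it is normal. For $D^\times$ these ideals are principal, because $\prod(1-\alpha_n/z)$ converges when $\alpha_n\to0$. So finite projective $\cO(D^\times)$-modules are free.

By Jouanolou's trick, a quasi-projective scheme $Y$ has a torsor under a vector bundle whose total space is affine. An analytic map from $\cX$ to $Y$ lifts to this torsor, and so comes from a morphism of schemes $\Spec\cO(\cX)\to Y$. This morphism is unique, since the $K$-points are dense. In particular an analytic map $\cX\to\cA_K^\an$ is the same as a principally polarised abelian scheme with level structure over $\cO(\cX)$.

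Let $\Omega$ be an algebraic closure of the fraction field of the ring of germs of analytic functions on punctured neighbourhoods of $0$. Let $L\subset\Omega$ be the field of germs with at worst a pole at $0$, and let $\overline{L}\subset\Omega$ be its algebraic closure. A Laurent series converging near the puncture lies in $L$ if and only if $v_t\geq-Ct$ for an unbounded set of $t$.

\begin{theo}\label{main} Let $f:D^\times\to\cA_K^\an$ be an analytic map, and let $A$ be the corresponding abelian scheme. Then $f$ extends to $D\to\cA_K^{\min,\an}$ if and only if $A_\Omega[p^\infty]$ is the base change of a $p$-divisible group over $\overline{L}$. In particular, $f$ extends if one of its fibres has $p$-rank at least $g-1$.
\end{theo}

We first attach an admissible module to $f$, using the following facts from \cite[Chapters IV--VI]{fc}. There is a smooth projective toroidal compactification $\overline{\cA}$ of $\cA$ over $\Z_p$ whose boundary is a relative simple normal crossings divisor. The first de Rham cohomology of the universal abelian scheme extends to a vector bundle $\cH$ on $\overline{\cA}$ with a logarithmic connection, and there is an exact sequence of vector bundles
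$$0\to\omega\to\cH\to\omega^\vee\to0.$$
For a suitable $m$, the sections of $(\det\omega)^{\otimes m}$ define a morphism from $\overline{\cA}$ onto $\cA^{\min}$, embedded in projective space.

Over $\cA$, the bundle $\cH$ realises the Dieudonn\'e crystal of the universal abelian scheme \cite{bbm}. Over $\overline{\cA}$ it underlies a logarithmic Dieudonn\'e crystal \cite[\S1.3]{mp}, which we use in the following form. Cover $\overline{\cA}$ by finitely many opens $\Spec B$ on which these bundles are free, with \'etale co-ordinates $x_i$ whose product defines the boundary. For the Frobenius lift $x_i\mapsto x_i^p$ on the $p$-adic completion $\widehat{B}$, the Frobenius and Verschiebung of $\cH$ are defined over $\widehat{B}$.

Put $\nabla_i=\nabla(x_i\partial/\partial x_i)$. If $\iota$ and $\iota'$ are maps from $B$ to a $p$-adically complete, $p$-torsion-free ring, congruent modulo $p$, with $\iota'(x_i)=u_i\iota(x_i)$ and $u_i\equiv1$ modulo $p$, then the crystal structure $\iota'^*\cH\cong\iota^*\cH$ is given by
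\begin{equation}\label{taylor}
\iota'(e)\mapsto\sum_{k=(k_i)}\prod_i\frac{(u_i-1)^{k_i}}{k_i!}\cdot\iota\Big(\prod_i\prod_{0\leq j<k_i}(\nabla_i-j)e\Big).
\end{equation}
The $p$-curvatures $\nabla_i^p-\nabla_i$ have square zero modulo $p$. So the last factor in (\ref{taylor}) is divisible by $p^{\sum\lfloor k_i/2p\rfloor}$.

\begin{prop}\label{geom} Given $f$, after increasing $a$ there is a free $S_a$-module $H$ lifting $f^*\cH$, and an unbounded set $T\subset[a,\infty)$, with the following properties.
\begin{enumerate}
\item The $M_I=H\otimes R_I$ form a $(\varphi,\nabla)$-module, and $H\otimes W(\Omega)$ with its Frobenius is the Dieudonn\'e module of $A_\Omega[p^\infty]$.
\item For $t\in T$, the map $f$ extends to $f_t:\Spec\cO_t^\circ\to\overline{\cA}$, and $H\otimes R_t^\intg$ has a basis $e_t$ which lifts a basis of $f_t^*\cH$ and in which $\Phi$, $p\Phi^{-1}$ and $\Theta$ have entries in $R_t^{\circ,\intg}$.
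\end{enumerate}
In particular, $M$ is admissible.
\end{prop}

\begin{proof} We have $S_a/p=\cO(D^\times)$. Points of smooth affine schemes lift along Henselian pairs \cite[Tag 07M7]{stacks}. So by Lemma \ref{rings} and Jouanolou's trick, $f$ lifts to $\tilde{f}:\Spec S_a\to\cA$. Put $H=\tilde{f}^*\cH$, with the pulled back connection $\theta$. It is projective and free modulo $p$, hence free. Its $p$-adic completion is the value of the Dieudonn\'e crystal of $A$ on $\widehat{S}_a$. It therefore carries a Frobenius $\varphi$ with $\theta\varphi=p\varphi\theta$, and its base change to $W(\Omega)$ is the Dieudonn\'e module.

For each chart $\Spec B$ containing the image of the generic point, choose finitely many generators of $B$, including the $x_i$, and write their images as fractions in $\cO(D^\times)$. Let $T$ be the set of $t\geq a$ such that none of the non-zero numerators and denominators has a zero of valuation $t$. Its complement is discrete. For $t\in T$, properness shows that $v_t$ has its centre in some chart, so $f$ induces a map $B\to\cO_t^\circ$. This is $f_t$. The image of $x_i$ is a unit of $\cO_t$, so it has the form $c_iz^{n_i}\overline{y}_i$ with $c_i\in K^\times$ and $\overline{y}_i$ a unit of $\cO_t^\circ$.

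Lift $\overline{y}_i$ to a unit $y_i$ of $R_t^{\circ,\intg}$. By \'etaleness, $f_t$ lifts to $\iota:\widehat{B}\to R_t^{\circ,\intg}$ with $\iota(x_i)=[c_i]z^{n_i}y_i$. Then
$$\frac{\sigma\iota(x_i)}{\iota(x_i^p)}=\frac{\sigma(y_i)}{y_i^p}\in1+pR_t^{\circ,\intg},\qquad\frac{\theta\iota(x_i)}{\iota(x_i)}=n_i+\frac{\theta y_i}{y_i}\in R_t^{\circ,\intg}.$$
By (\ref{taylor}), the matrices $\Phi$, $p\Phi^{-1}$ and $\Theta$ in a basis $e_t$ of $\iota^*\cH$ have entries in $R_t^{\circ,\intg}$.

Since $p$ lies in the Jacobson radical of $R_t^\intg$, the lift $\tilde{f}$ gives a second map $\iota':B\to R_t^\intg$, and $u_i=\iota'(x_i)/\iota(x_i)$ lies in $1+pR_t^\intg$. By (\ref{interp}) we have $\nu_{r,t}(u_i-1)\geq1-1/(4p)$ for small $r$. As $v_p(k_i!)\leq k_i$, the $k$-th term of (\ref{taylor}) has $\nu_{r,t}\geq\sum k_i/(4p)-C$. So (\ref{taylor}) converges over $R_t^\intg$ itself, and not only over its completion. It is the identity modulo $p$, so $e_t$ is a basis of $H\otimes R_t^\intg$, which proves (2).

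Finally, in a basis of $H$ the entries of $\Phi$ and $p\Phi^{-1}$ are series lying in $R_t$ for all $t\in T$. They therefore lie in $R_I$ whenever the endpoints of $I$ are in $T$. This gives (1) after increasing $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] If $f$ extends then $A_\Omega$ is itself defined over $L$. If one fibre has $p$-rank at least $g-1$ then so does $A_\Omega$. Its local-local part then has height $0$ or $2$, so $A_\Omega[p^\infty]$ is defined over $\overline{\mathbb{F}}_p$. It remains to show that $f$ extends when $A_\Omega[p^\infty]$ is defined over $\overline{L}$.

Let $\epsilon$ be a generator of $f^*\det\omega^\vee$. For $t\in T$ let $v_t(\epsilon)$ be the valuation of its co-ordinate with respect to a generator of $f_t^*\det\omega^\vee$. It suffices to prove that
\begin{equation}\label{goal}
v_t(\epsilon)\geq-Ct\qquad\text{for all large }t\in T.
\end{equation}
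Indeed, if $s$ is a section of $(\det\omega)^{\otimes m}$ on $\overline{\cA}$, then $\langle f^*s,\epsilon^{\otimes m}\rangle\in\cO(D^\times)$ has $v_t\geq mv_t(\epsilon)$. So by (\ref{goal}) it has at worst a pole at $0$. These functions are homogeneous co-ordinates for $f$, which therefore extends to $D\to\cA_K^{\min,\an}$.

The hypothesis is preserved by enlargements, and (\ref{goal}) can be checked after one. By Theorem \ref{removable} we may thus assume that $M$ has a regular model. Let $e$ be a basis of it, scaled to lie in $H$, with Frobenius matrix $\Phi$.

We first compare $e$ with the bases $e_t$. Write $e=e_tU_t$, and let $\Phi^{(t)}$ be the Frobenius matrix of $e_t$. Then $U_t$ has entries in $R_t^\intg$ and $\Phi^{(t)}\sigma(U_t)=U_t\Phi$, so
$$U_t=\psi\big((\Phi^{(t)})^{-1}U_t\Phi\big).$$
Now $p(\Phi^{(t)})^{-1}$ has entries in $R_t^{\circ,\intg}$ and $\Phi$ has entries in $R_a^+$. So Lemma \ref{contract} applies to this equation with $h$ independent of $t$, and it gives
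\begin{equation}\label{ubound}
\gamma_t(U_t)\leq4h^2\qquad\text{for all }t\in T.
\end{equation}

Next we use the hypothesis. As $\Phi$ has entries in $R_a^+\subset W(\overline{L})[1/p]$, the basis $e$ descends the isocrystal $H\otimes W(\Omega)[1/p]$ to $\overline{L}$. By hypothesis the lattice $H\otimes W(\Omega)$ also has a descent to $\overline{L}$. Morphisms of isocrystals do not change under extension of algebraically closed fields, so the two descents of the isocrystal agree. Hence $H\otimes W(\Omega)$ has a basis $eQ$, where $Q$ is an invertible matrix over $W(\overline{L})[1/p]$. By $p$-adic approximation we may assume that $Q$ has only finitely many non-zero digits.

After increasing $a$, these digits are roots of monic polynomials with coefficients in $\cO(D^\times)\cap L$. They then lie in the integral closure $\overline{\cO}$ of $\cO(D^\times)$ in $\Omega$, which is a perfect ring. Moreover, they have valuation $\geq-Ct$ under every $\cO(D^\times)$-embedding $\overline{\cO}\to\Omega_t$. Reducing $eQ=e_tU_tQ$ modulo $p$ and using (\ref{ubound}), we obtain elements of $f^*\cH\otimes\overline{\cO}$ which form a basis over $\Omega$. Under every such embedding, their co-ordinates in a basis of $f_t^*\cH$ have valuation $\geq-Ct$.

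Choose $g$ of these elements whose images in $\omega^\vee$ are independent. The exterior product of the images is $\delta\epsilon$ for some non-zero $\delta\in\overline{\cO}$, and
$$v_t(\delta')+v_t(\epsilon)\geq-Ct$$
for every conjugate $\delta'\in\Omega_t$ of $\delta$. The constant term of the minimal polynomial of $\delta$ is a non-zero element of $\cO(D^\times)$. Looking at any one of its monomials shows that it has $v_t\leq Ct$. So for each $t$ some conjugate has $v_t(\delta')\leq Ct$, and (\ref{goal}) follows.
\end{proof}

The hypothesis of Theorem \ref{main} can always be arranged by an isogeny. This rests on the following case of \cite[Theorem 2.1 and Corollary 1.5]{oz}: every $p$-divisible group over a field of characteristic $p$ admits an isogeny, defined over that field, to one whose geometric fibre can be defined over $\overline{\mathbb{F}}_p$.

\begin{theo}\label{isog} Let $A$ be the abelian scheme corresponding to an analytic map $\cX\to\cA_K^\an$.
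\begin{enumerate}
\item If $\cX=D^\times$, then $A$ admits an isogeny of $p$-power degree to the base change of a semi-abelian scheme over $\cO(D)$.
\item If $\cX=X^\an$ for a smooth connected affine curve $X$, then $A$ admits an isogeny of $p$-power degree to the base change of an abelian scheme over $X$.
\end{enumerate}
\end{theo}

\begin{proof} Apply the result just quoted over $\Frac\cO(\cX)$. Since $\cO(\cX)$ is a Pr\"ufer domain, the closure in $A$ of the kernel of the isogeny is finite and locally free. Let $A'$ be the quotient. It is a polarisable abelian scheme with constant $N$-torsion, and its geometric generic $p$-divisible group is defined over $\overline{\mathbb{F}}_p$.

By Zarhin's trick $Z=(A'\times A'^\vee)^4$ has a principal polarisation, so it defines a map $\cX\to\cA_{8g,N,K}^\an$. By Theorem \ref{main} this extends over every puncture. Using GAGA in case (2), we see that $Z$ with its level structure comes from an abelian scheme $Z_0$ over the Dedekind ring $\cO(D)[1/z]$, respectively $\cO(X)$.

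As $Z_0[N]$ is constant and $N\geq3$, all geometric endomorphisms of the generic fibre of $Z_0$ are rational \cite{silv}, and so extend to $Z_0$. In particular the idempotent cutting out $A'$ descends, and hence so does $A'$. In case (1) the descended abelian scheme has semi-abelian reduction at $0$ by Raynaud's criterion \cite[Expos\'e IX, 4.7]{sga7}, again because its $N$-torsion is constant.
\end{proof}

We turn to algebraicity. Let $Y$ be a quasi-projective variety with a quasi-finite map to $\cA_K$. Call an open subset $Y^\circ\subset Y$ \emph{central} if the $p$-divisible group at every geometric point of $Y^\circ$ can be defined over $K$. The locus of $p$-rank at least $g-1$ is always central, for example in $\cA_K$ or in the moduli space of curves with level structure. So is a central leaf \cite{oortfol}, viewed as an open subset of its closure.

\begin{cor}\label{alg} Let $Y^\circ\subset Y$ be central.
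\begin{enumerate}
\item Every analytic map $D^\times\to Y^\an$ whose image meets $Y^\circ$ extends to a map from $D$ to any projective compactification of $Y$.
\item If $X$ is an integral variety over $K$, then every analytic map $f:X^\an\to Y^\an$ whose image meets $Y^\circ$ is algebraic.
\end{enumerate}
\end{cor}

\begin{proof} In (1) the generic point maps to $Y^\circ$, so Theorem \ref{main} applies to the composite map to $\cA_K$. By quasi-finiteness, the ratios of the homogeneous co-ordinates of our map are elements of $\Frac\cO(D^\times)$ which are algebraic over $L$. After shrinking $D$, such an element is integral over $\cO(D^\times)\cap L$. It thus lies in $\cO(D^\times)$ and has $v_t\geq-Ct$, so it lies in $L$. This proves (1), and by GAGA it proves (2) for smooth curves.

In characteristic zero, reductions to the case of curves are given in \cite{jk,sun}; here is a direct argument. The analytification of an integral variety is reduced and irreducible \cite[Theorem 2.3.1]{conrad}. So there is a smooth point $x\in X$ with $f(x)\in Y^\circ$. Choose \'etale co-ordinates $y_1,\ldots,y_n$ centred at $x$, and let $h\in K[\![y_1,\ldots,y_n]\!]$ be the pullback of a function regular at $f(x)$.

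By the case of curves, $h(s,c_2s,\ldots,c_ns)$ is algebraic over $K(s)$ for every $c\in K^{n-1}$. The existence of a non-zero polynomial relation of given degree between this series and $s$ is a Zariski closed condition on $c$. As $K$ is uncountable, for some degree the condition holds identically, and hence at the generic point. So $h$ is algebraic over $K(y_1,\ldots,y_n)$.

The Zariski closure $\Gamma\subset X\times Y$ of the graph of $f$ is therefore integral of dimension $n$. The graph is a closed analytic subspace of $\Gamma^\an$ of the same dimension, so it equals $\Gamma^\an$. Thus $\Gamma\to X$ is an isomorphism, and $f$ is algebraic.
\end{proof}

\begin{cor} Let $f:\mathbb{G}_m^\an\to\cA_K^\an$ be an analytic map. Then its geometric generic fibre is isogenous to an abelian variety defined over $K$. If $f$ factors through some $Y$ as above and meets a central open subset, then $f$ is constant.
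\end{cor}

\begin{proof} By Theorem \ref{isog} and its proof, the family is isogenous to an abelian scheme over $\mathbb{G}_m$ with constant $N$-torsion. For a prime $l\mid N$ the $l$-adic monodromy group is pro-$l$. It is therefore generated by inertia at $0$, which acts unipotently by Raynaud's criterion. The monodromy representation is also semisimple \cite[3.4.13]{weil2}, hence trivial. An abelian scheme on a smooth curve with trivial $l$-adic monodromy has geometric generic fibre isogenous to a constant abelian variety \cite[Theorem 2.1]{oortsub}, which proves the first claim.

In the situation of the second claim, an isogeny from the constant abelian variety induces a homomorphism between $p$-divisible groups defined over $K$. So its kernel is defined over $K$. The geometric generic fibre is then defined over $K$, along with its polarisation and level structure, and $f$ is constant.
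\end{proof}

\begin{rem} For $g\geq2$, multiply a non-constant family of principally polarised supersingular abelian surfaces over $\mathbb{P}^1$ by $g-2$ constant ordinary elliptic curves (see \cite{mb}, and also \cite[Theorem 6.4]{hk}). This gives a non-constant map $\mathbb{P}^1\to\cA_K$ whose fibres all have $p$-rank $g-2$. Compose it with a function $h\in\cO(D^\times)$ not lying in $L$. If the result extended over $0$ then $h$ would be algebraic over $L$, and the proof of Corollary \ref{alg}(1) would give $h\in L$. So the bound $g-1$ in Theorem \ref{main} cannot be lowered, and the isogeny in Theorem \ref{isog} cannot be omitted.
\end{rem}

\end{document}
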